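\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{main}{Main Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ao}{A^{\circ}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[The sharp curvature estimate for stable $H$-surfaces]
{The sharp curvature estimate for stable $H$-surfaces in 3-manifolds and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53A10, 53C42}
\keywords{constant mean curvature, stability, curvature estimates, best constant, Enneper's surface}

\begin{abstract}
We prove that a stable $H$-surface in a Riemannian 3-manifold satisfies
$|A|\le \frac{8\sqrt2}{3d}+425\sqrt\Lambda$, where $d$ is the intrinsic distance to the boundary and $\Lambda$ bounds the ambient sectional curvature at the points of the surface. Nothing is assumed about the manifold away from the surface. The constant $8\sqrt2/3$ is optimal in every 3-manifold, and in $\R^3$ equality characterizes the maximal centered stable disk of Enneper's surface. We give applications to space forms and to Killing submersions.
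\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma\looparrowright M$ be a connected surface with trivial normal bundle, immersed in a smooth Riemannian 3-manifold $(M,g)$. We write $N$ for a unit normal field, $A$ for the second fundamental form, $H=\frac12\operatorname{tr}A$ for the mean curvature and $K$ for the Gauss curvature. The surface is an \emph{$H$-surface} if $H$ is constant, and it is then called \emph{stable} if
\begin{equation}\label{stab}
\int_\Sigma|\nabla u|^2\ \ge\ \int_\Sigma\big(|A|^2+\Ric(N)\big)u^2
\end{equation}
for all smooth $u$ with compact support in the interior of $\Sigma$.

For an interior point $p$, let $d(p,\partial\Sigma)\in(0,+\infty]$ be the radius of the largest open disk of $T_p\Sigma$, centered at the origin, on which the exponential map of the interior of $\Sigma$ is defined. If $\Sigma$ is complete, this is the intrinsic distance to the boundary, and it is infinite when the boundary is empty. We say that $|\sec|\le\Lambda$ \emph{along} $\Sigma$ if the sectional curvatures of $M$ satisfy this bound for all 2-planes based at points of $\Sigma$.

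The first curvature estimate for minimal graphs is due to Heinz \cite{He}. In 1960, Osserman \cite{Os} gave estimates in terms of the intrinsic distance. In particular, he obtained the sharp inequality $|K(p)|\,d(p,\partial\Sigma)^2\le 64/9$ at a point of a minimal graph where the tangent plane is horizontal. His method rests on the Weierstrass representation and on a restriction on the image of the Gauss map. In 1983, Schoen \cite{Sc} proved that
\begin{equation}\label{schoen}
|A(p)|\,d(p,\partial\Sigma)\le C
\end{equation}
for all stable minimal surfaces in $\R^3$, with a version in 3-manifolds. B\'erard and Hauswirth \cite{BH} and Zhang \cite{Zh} treated $H$-surfaces. In 2010, Rosenberg, Souam and Toubiana \cite{RST} showed by a blow-up argument that there is a universal constant $C$ such that
\begin{equation}\label{rst}
|A(p)|\,\min\Big\{d(p,\partial\Sigma),\frac{\pi}{2\sqrt\Lambda}\Big\}\le C
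\end{equation}
for every stable $H$-surface, provided that $M$ is complete and $|\sec|\le\Lambda$ on all of $M$.

Later work has enlarged the class to which (\ref{rst}) applies. Meeks and P\'erez \cite[Theorem 7.1]{MP}, following Ros \cite{Ro}, included one-sided minimal surfaces. Chodosh, Li and Stryker \cite{CLS} treated minimal hypersurfaces of 4-manifolds, and Miranda \cite[Theorem F]{Mi} treated $H$-hypersurfaces up to ambient dimension 6. The Bernstein theorems needed in dimension 7 were obtained by Hong, Li and Wang \cite{HLW} and by Wang \cite{Wa}. These estimates come from compactness arguments, which give no value for $C$. Optimal constants are known in two neighboring problems: Mazet \cite{Ma} proved that $d(p,\partial\Sigma)\le\pi/(2|H|)$ for stable $H$-surfaces in $\R^3$, and Kalaj and Melentijevi\'c \cite{KM} found the best constant in Heinz's estimate for graphs over a round disk. To our knowledge, the best constant in (\ref{schoen}) has not been determined, even for minimal surfaces in $\R^3$.

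In this paper we find that constant, for all $H$ and in all 3-manifolds. We call \emph{Enneper's disk}, and denote by $\En$, the minimal surface
\[
w\longmapsto \operatorname{Re}\Big(w-\frac{w^3}3,\ i\Big(w+\frac{w^3}3\Big),\ w^2\Big),\qquad |w|<1 .
\]
Its metric is $(1+|w|^2)^2|dw|^2$ and $|A|^2=8(1+|w|^2)^{-4}$. It is stable, because $(1-|w|^2)/(1+|w|^2)$ is a positive Jacobi function. At its center, $|A|=2\sqrt2$ and the distance to the boundary is $4/3$.

\begin{main}
Let $(M,g)$ be a smooth Riemannian 3-manifold, not necessarily complete. Let $\Sigma\looparrowright M$ be a stable $H$-surface with trivial normal bundle such that $|\sec|\le\Lambda$ along $\Sigma$. Then, at any interior point $p$,
\begin{equation}\label{main}
|A(p)|\ \le\ \frac{8\sqrt2}{3\,d(p,\partial\Sigma)}+425\sqrt\Lambda .
\end{equation}
If $\Lambda=0$ and $d(p,\partial\Sigma)<+\infty$, equality holds if and only if, up to a homothety, the two fundamental forms of $\Sigma$, pulled back by $\exp_p$ to the open disk of radius $d(p,\partial\Sigma)$, are those of $\En$, with $p$ corresponding to the center.
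\end{main}

This improves (\ref{rst}) in three ways. First, the coefficient of $1/d(p,\partial\Sigma)$ is optimal, and this is so in each individual manifold (Proposition \ref{P.sharp}). Second, the estimate is explicit; it gives (\ref{rst}) with $C=672$. Third, completeness and the curvature bound away from $\Sigma$ are dropped. For minimal surfaces in $\R^3$, the theorem says that stability alone implies Osserman's inequality $|K(p)|\,d(p,\partial\Sigma)^2\le64/9$. A finer version at small scales is given in Theorem \ref{T.local}. We do not claim that the number 425 is optimal, and our method is specific to surfaces.

\medskip

Let us describe the proof when $M=\R^3$. Put $q=|A|^2/2$ and suppose that $q(p)\ge4$ and $d(p,\partial\Sigma)>4/3$. Multiplying the induced metric by $q$ gives a metric of curvature at most 1. This fact, and its use together with Bol's isoperimetric inequality, go back to Barbosa and do Carmo \cite{BdC} and Ruchert \cite{Ru}. We follow the conformal radius of the geodesic disks centered at $p$ by means of Hadamard's variational formula. This leads to a differential inequality for the integral of $q$ over these disks, which is an equality on $\En$. We then insert the Jacobi function of $\En$ into (\ref{stab}), as a function of the distance to $p$. Radial test functions of this kind are due to Pogorelov \cite{Po} and Colding and Minicozzi \cite{CM}. The result is a linear functional of the total curvature, whose weight changes sign. We show that Enneper's disk nevertheless minimizes it among the solutions of the differential inequality. The differential inequality and this minimizing property are the main new points.

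In a general 3-manifold, the Codazzi equation contributes an error term. We keep it in divergence form and remove it by solving a Dirichlet problem on the surface. Thus the ambient curvature is never differentiated, and no chart of $M$ is used.

\medskip

For complete surfaces we obtain the following.

\begin{cor}
Let $\Sigma\looparrowright M$ be a complete stable $H$-surface without boundary and with trivial normal bundle, in an arbitrary Riemannian 3-manifold.
\begin{itemize}
\item If $|\sec|\le\Lambda$ along $\Sigma$, then $|A|\le425\sqrt\Lambda$, whether or not $\Sigma$ is compact.
\item If $|\sec|\le a^2/r^2$ along $\Sigma$, where $a\ge0$ and $r$ is the intrinsic distance to a fixed point, then $|A|\le(8+850a)/r$.
\end{itemize}
\end{cor}

\begin{proof}
The first assertion is (\ref{main}) with $d(p,\partial\Sigma)=+\infty$. For the second, apply (\ref{main}) to the geodesic disk of center $p$ and radius $r(p)/2$, along which $|\sec|\le4a^2/r(p)^2$.
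\end{proof}

\section{Proof of the Main Theorem}

We will use Bol's inequality \cite{Bo}; see also \cite{BdC2}.

\begin{thm}\label{T.bol}
Let $\Omega$ be a compact smooth Riemannian surface diffeomorphic to a closed disk, with Gauss curvature at most $k$. Then its area $a$ and the length $L$ of its boundary satisfy $L^2\ge a(4\pi-ka)$.
\end{thm}

The next lemma is a classical type of consequence, cf.\ Bandle \cite{Ba}. Green functions vanish on the boundary and satisfy $-\Delta G=\delta$.

\begin{lem}\label{L.green}
In Theorem \ref{T.bol}, assume that $k\ge0$ and $ka\le2\pi$. Then the Green function $G$ of $\Omega$, with any interior pole, satisfies
\[
k\int_\Omega G\le-\log\Big(1-\frac{ka}{4\pi}\Big),\qquad
\int_\Omega|\nabla G|\le\sqrt{\frac{2a}{\pi}} .
\]
\end{lem}

\begin{proof}
By uniformization, the sets $\{G\ge s\}$ are smooth disks and $G$ has no critical point. Call $a(s)$ their areas and $L(s)$ their boundary lengths. Since $\int_{\{G=s\}}|\nabla G|=1$, the coarea formula, the Cauchy--Schwarz inequality and Theorem \ref{T.bol} give
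\[
-a'(s)\ge L(s)^2\ge a(s)\big(4\pi-ka(s)\big)\ge2\pi a(s).
\]
Hence $ka(s)\le -ka'(s)/(4\pi-ka(s))$ and $L(s)\le-a'(s)/\sqrt{2\pi a(s)}$. Integrate both inequalities over $s\in(0,+\infty)$.
\end{proof}

The ambient manifold enters only through the following lemma.

\begin{lem}\label{L.simons}
Let $\Sigma$ be an $H$-surface along which $|\sec|\le\Lambda$. Let $m>0$ satisfy $m\ge2\Lambda$, and put $q=\frac12|A|^2+m$. Then
\begin{equation}\label{gauss}
-q\le K\le H^2+\Lambda\le q,\qquad |A|^2+\Ric(N)\ge2q-3m,
\end{equation}
and there is a smooth vector field $X$ on $\Sigma$ such that
\begin{equation}\label{simons}
\Delta\log q\ge2K-2q+\dv X,\qquad |X|\le\frac{\Lambda}{\sqrt m}.
\end{equation}
\end{lem}

\begin{proof}
Let $\Ao$ be the traceless part of the shape operator and $\pm f$ its eigenvalues, $f\ge0$. Put $\mu=H^2+m$, so that $q=f^2+\mu$. The Gauss equation $K=\sec(T\Sigma)+H^2-f^2$ and the bound $\Ric(N)\ge-2\Lambda$ give (\ref{gauss}).

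As $H$ is constant, the Codazzi equation says that $\langle\dv\Ao,v\rangle=\pm\Ric(N,v)$ for tangent vectors $v$. If $(v,v',N)$ is orthonormal, then
\[
2\Ric(N,v)=\sec(N+v,v')-\sec(N-v,v').
\]
Therefore $|\dv\Ao|\le\Lambda$. We set $X=2q^{-1}\Ao(\dv\Ao)$. This field is smooth, and $|X|\le2f\Lambda/(f^2+\mu)\le\Lambda/\sqrt m$.

Near a point where $f>0$, take an orthonormal frame with $\Ao e_1=fe_1$ and $\Ao e_2=-fe_2$, and put $\omega_i=\langle\nabla_{e_i}e_1,e_2\rangle$. The field
\[
\eta=2(\nabla_{e_1}e_1+\nabla_{e_2}e_2)=-2\omega_2e_1+2\omega_1e_2
\]
satisfies $\dv\eta=2K$ by the structure equation. Moreover,
\[
\dv\Ao=\big(e_1(f)+2f\omega_2\big)e_1-\big(e_2(f)-2f\omega_1\big)e_2 .
\]
Thus $E:=f^{-1}\Ao(\dv\Ao)$ equals $\nabla f-f\eta$, and $|E|\le\Lambda$. It follows that $\nabla\log q-X=2f^2\eta/q$. Since $\nabla(f^2/q)=2\mu f\nabla f/q^2$, we get
\[
\Delta\log q-\dv X=\frac{4Kf^2}{q}+\frac{4\mu}{q^2}\langle f\eta+E,f\eta\rangle
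\ \ge\ \frac{4Kf^2}{q}-\frac{\mu\Lambda^2}{q^2}.
\]
The inequality between the two extreme terms is trivial in the interior of $\{f=0\}$. By continuity, it holds on all of $\Sigma$.

Finally, write $K=\mu-f^2-\nu$ with $\nu=m-\sec(T\Sigma)$. We have $\Lambda\le\nu\le4\mu$ and $q\ge\Lambda$, so
\[
\frac{4Kf^2}{q}-2K+2q=\frac2q\big(K(f^2-\mu)+q^2\big)
=\frac2q\big((4\mu-\nu)f^2+\nu\mu\big)\ge\frac{\mu\Lambda^2}{q^2}.
\]
This proves (\ref{simons}).
\end{proof}

By a \emph{polar disk} we mean a disk with a smooth metric $h$ for which the geodesic polar coordinates at the center $p$ are globally defined: $h=dr^2+J(r,\theta)^2d\theta^2$, with $J>0$ for $r>0$. We denote by $B_r$ the concentric closed disk of radius $r$. Given a function $q\ge0$, we put
\[
\ell(r)=\frac1{2\pi}\operatorname{Length}(\partial B_r),\qquad
\sigma(r)=\frac1{2\pi}\int_{B_r}q .
\]
If $K\ge-q$, the Gauss--Bonnet formula gives
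\begin{equation}\label{GB}
\ell'(r)=1-\frac1{2\pi}\int_{B_r}K\le1+\sigma(r).
\end{equation}

We now prove the differential inequality announced in the introduction.

\begin{prop}\label{P.growth}
Let $q$ be a smooth positive function on a polar disk such that
\[
K\ge-q\qquad\text{and}\qquad\Delta\log q\ge2K-2q .
\]
Then, for any $r>0$ with $\sigma(r)\le1$,
\begin{equation}\label{growth}
\sigma'(r)\ \ge\ q(p)\Big(1-\frac{\sigma(r)}2\Big)^3\int_0^r\Big(1-\frac{\sigma(s)}2\Big)ds .
\end{equation}
\end{prop}

\begin{proof}
Let $G_r$ be the Green function of $B_r$ with pole $p$, and put $t(r)=\int_{B_r}qG_r$. The metric $qh$ has curvature $(K-\frac12\Delta\log q)/q\le1$. It has the same Green function as $h$, and it gives $B_r$ the area $2\pi\sigma(r)$. By Lemma \ref{L.green},
\begin{equation}\label{t}
e^{-t(r)}\ge1-\frac{\sigma(r)}2 .
\end{equation}

Choose a conformal coordinate $w$ mapping $B_r$ diffeomorphically onto the closed unit disk, with $w(p)=0$. Write $h=\lambda^2|dw|^2$ and let $\rho(r)=\lambda(p)$ be the conformal radius. Then $G_r=-\frac1{2\pi}\log|w|$, so that
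\[
2\pi G_r=-\log d(p,\cdot)+\log\rho(r)+o(1)\quad\text{near }p,\qquad
|\nabla G_r|=\frac1{2\pi\lambda}\quad\text{on }\partial B_r .
\]
Denote by $[v]$ the mean value of a function $v$ on $\partial B_r$ with respect to $\arg w$. For $v$ smooth on $B_r$, Green's formula reads $[v]=v(p)+\int_{B_r}G_r\Delta v$. Put $n=-\int_{B_r}KG_r$, and note that $n\le t$. Since $\Delta\log\lambda=-K$, we obtain
\begin{equation}\label{means}
[\log\lambda]=\log\rho+n,\qquad [\log q]\ge\log q(p)-2n-2t .
\end{equation}

The disks $B_r$ form a smooth family whose boundary moves with unit normal speed. Hence $\partial G_r/\partial r$, the derivative with respect to the parameter, is harmonic in $B_r$ and equals $|\nabla G_r|$ on $\partial B_r$. Its value at $p$ is $\rho'/(2\pi\rho)$. The mean value property gives Hadamard's formula $\rho'/\rho=[\lambda^{-1}]$. By Jensen's inequality and (\ref{means}),
\[
\rho'\ge\rho\,e^{-[\log\lambda]}=e^{-n}\ge e^{-t}.
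\]
Using (\ref{t}) at all radii up to $r$, we get $\rho(r)\ge\int_0^r(1-\sigma/2)$. A second application of Jensen's inequality gives
\[
\sigma'=[q\lambda]\ge e^{[\log q]+[\log\lambda]}\ge q(p)\,\rho\,e^{-n-2t}\ge q(p)\,\rho\,e^{-3t}.
\]
Together with (\ref{t}), this proves (\ref{growth}).
\end{proof}

Next we record the corresponding quantities on $\En$. For $r\in[0,4/3]$, define $x=x(r)\in[0,1]$ by $r=x+x^3/3$, and put
\begin{equation}\label{model}
\ell_0=x(1+x^2),\qquad\sigma_0=\frac{2x^2}{1+x^2},\qquad
\varphi=1-\sigma_0=\frac{1-x^2}{1+x^2}.
\end{equation}
Primes denote derivatives with respect to $r$. The metric of $\En$ is $dr^2+\ell_0^2d\theta^2$, and one checks that
\begin{equation}\label{modeleq}
x'=1-\frac{\sigma_0}2,\quad \sigma_0'=4x\Big(1-\frac{\sigma_0}2\Big)^3,\quad
\ell_0'=1+\sigma_0,\quad(\ell_0\varphi')'+2\sigma_0'\varphi=0 .
\end{equation}
We introduce the weight
\begin{equation}\label{weight}
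W(r)=-4\varphi(r)\varphi'(r)-\int_r^{4/3}\varphi'(s)^2ds .
\end{equation}
On a closed polar disk of radius $4/3$, consider the quantity
\[
I:=\frac1{2\pi}\int\big(2q\varphi^2-|\nabla\varphi|^2\big)=\int_0^{4/3}\big(2\sigma'\varphi^2-\ell\varphi'^2\big)\,dr ,
\]
and put $D(r)=r+\int_0^r\sigma-\ell(r)$. Integration by parts gives
$I=\int\sigma W-\int r\varphi'^2+\int D\varphi'^2$. For the pair $(\ell_0,\sigma_0)$, both $I$ and $D$ vanish by (\ref{modeleq}), so $\int\sigma_0W=\int r\varphi'^2$. Consequently
\begin{equation}\label{I}
I=\int_0^{4/3}(\sigma-\sigma_0)W\,dr+\int_0^{4/3}D\varphi'^2\,dr .
\end{equation}
When $K\ge-q$, we have $D\ge0$ by (\ref{GB}). The first integral is estimated in Proposition \ref{P.ode} of the appendix.

\medskip

We will deduce (\ref{main}) from the following \emph{local} result.

\begin{thm}\label{T.local}
Let $\Sigma\looparrowright M$ be a stable $H$-surface with trivial normal bundle. Let $p$ be an interior point and let $R\le d(p,\partial\Sigma)$ be a positive real number. Assume that $|\sec|\le\Lambda$ along the open geodesic disk of $\Sigma$ with center $p$ and radius $R$, and that $\Lambda R^2\le10^{-4}$. Then
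\[
|A(p)|\le\frac{8\sqrt2}{3R}\exp\big(50(\Lambda R^2)^{2/3}\big).
\]
\end{thm}

\begin{proof}
It suffices to treat $\Lambda>0$. Suppose that the conclusion fails. The exponential factor is less than $1.12$. Hence, after decreasing $R$, we may assume that $R<d(p,\partial\Sigma)$, that $|\sec|\le\Lambda$ along the closed geodesic disk, and that $|A(p)|R=\frac{8\sqrt2}3b$, where
\begin{equation}\label{b}
\exp\big(50(\Lambda R^2)^{2/3}\big)<b\le\frac98 .
\end{equation}
We rescale so that $R=4/3$. Then $|A(p)|^2=8b^2$ and $\Lambda\le\frac9{16}10^{-4}$. We apply Lemma \ref{L.simons} with $m=\Lambda^{2/3}$, which satisfies $2\Lambda\le m<1/600$. This provides $q$ and $X$, with $q(p)\ge4b^2$ and $|X|\le m$.

\medskip\noindent\emph{Step 1. Reduction to a polar disk.}
Since $H$ is constant, $H^2\le|A(p)|^2/2\le81/16$. Thus
\[
K\le H^2+\Lambda<5.1<(3\pi/4)^2 .
\]
By Sturm's comparison theorem, $\exp_p$ is a local diffeomorphism on the closed disk of radius $4/3$. With the pulled-back metric, this disk is a polar disk $B_R$, immersed in $M$ as an $H$-surface.

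It is again stable. Indeed, its image lies in a relatively compact smooth domain of the interior of $\Sigma$ (possibly $\Sigma$ itself, if $\Sigma$ is closed). The first eigenfunction $u>0$ of the stability operator on that domain satisfies $\Delta u+(|A|^2+\Ric(N))u\le0$. So does $u\circ\exp_p$, and the existence of such a positive function implies stability \cite{FS}. By (\ref{gauss}), any smooth function $\zeta$ on $[0,R]$ with $\zeta(R)=0$ therefore satisfies
\begin{equation}\label{radial}
\int_0^R\big(2\sigma'\zeta^2-\ell\zeta'^2\big)\,dr\le3m\int_0^R\ell\zeta^2\,dr .
\end{equation}

\medskip\noindent\emph{Step 2. An area bound.}
As in \cite{Po,CM}, take $\zeta=R-r$. By (\ref{GB}),
\[
\int_0^R2\sigma'\zeta^2=4\int_0^R\sigma\zeta\ge4\int_0^R(\ell'-1)\zeta=4\int_0^R\ell-2R^2 .
\]
Hence $(3-3mR^2)\int_0^R\ell\le2R^2$. As $3mR^2<1/3$, we obtain
\begin{equation}\label{area}
\int_0^R\ell\le\frac43,\qquad\text{that is,}\qquad\Area(B_R)\le\frac{8\pi}3 .
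\end{equation}
Now take $\zeta=\varphi$ in (\ref{radial}). Since $0\le\varphi\le1$, we deduce from (\ref{I}) and (\ref{area}) that
\begin{equation}\label{upper}
\int_0^{4/3}(\sigma-\sigma_0)W\,dr\le I\le4m .
\end{equation}

\medskip\noindent\emph{Step 3. Removal of the divergence term.}
Let $r_*$ be the largest $r\le4/3$ such that $\sigma(r)\le1$. Solve $\Delta\psi=\dv X$ in $B_{r_*}$, with $\psi=0$ on the boundary. The value of $\psi$ at an interior point is $\int\langle\nabla G,X\rangle$, where $G$ is the Green function of $B_{r_*}$ with pole at that point. The number $k=H^2+\Lambda$ satisfies $K\le k\le q$, and therefore $k\Area(B_{r_*})\le2\pi\sigma(r_*)\le2\pi$. Lemma \ref{L.green} and (\ref{area}) give
\[
|\psi|\le m\sqrt{16/3}\le\varepsilon:=2.31\,m .
\]
On $B_{r_*}$, put $\tilde q=qe^{\varepsilon-\psi}$. Then $q\le\tilde q\le e^{2\varepsilon}q$, and by Lemma \ref{L.simons},
\[
K\ge-\tilde q,\qquad\Delta\log\tilde q\ge2K-2q\ge2K-2\tilde q,\qquad\tilde q(p)\ge4b^2 .
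\]
So Proposition \ref{P.growth} applies to $\tilde q$ and to $\tilde\sigma(r)=\frac1{2\pi}\int_{B_r}\tilde q$.

\medskip\noindent\emph{Step 4. The contradiction.}
Define $\bar\sigma=\min\{\tilde\sigma,1\}$ on $[0,r_*]$ and $\bar\sigma=1$ on $(r_*,4/3]$. This function is continuous, because $\tilde\sigma(r_*)\ge\sigma(r_*)=1$ when $r_*<4/3$. By Step 3 and Proposition \ref{P.ode}(2),
\[
\int_0^{4/3}(\bar\sigma-\sigma_0)W\,dr\ge\frac15\log b .
\]
Let $\sigma_1=\min\{\sigma,1\}$. We have $\sigma_1\le\bar\sigma\le e^{2\varepsilon}\sigma_1$, whence $0\le\bar\sigma-\sigma_1\le2\varepsilon$. Moreover, $W$ is bounded above by the nonnegative function $-4\varphi\varphi'$, whose integral is 2. Thus
\[
\int_0^{4/3}(\sigma_1-\bar\sigma)W\,dr\ge-4\varepsilon .
\]
Finally, $\sigma-\sigma_1$ is nonnegative and nondecreasing, so $\int(\sigma-\sigma_1)W\ge0$ by Proposition \ref{P.ode}(1). Adding these three inequalities and using (\ref{upper}), we find
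\[
\log b\le5(4\varepsilon+4m)<67\,m .
\]
On the other hand, (\ref{b}) gives $\log b>50(16/9)^{2/3}m>73\,m$. This is a contradiction.
\end{proof}

We can now prove the Main Theorem. Put $d=d(p,\partial\Sigma)$. If $\Lambda=0$, let $R$ tend to $d$ in Theorem \ref{T.local}. If $\Lambda>0$, take $R=\min\{d,1/(100\sqrt\Lambda)\}$. By convexity, $\exp(50s^{4/3})\le1+12s$ for $0\le s\le1/100$. Therefore
\[
|A(p)|\le\frac{8\sqrt2}3\Big(\frac1R+12\sqrt\Lambda\Big)\le\frac{8\sqrt2}3\Big(\frac1d+112\sqrt\Lambda\Big),
\]
which implies (\ref{main}).

\medskip

It remains to study the case of equality when $\Lambda=0$. The condition in the statement is clearly sufficient. Conversely, assume equality and rescale so that $d=4/3$ and $|A(p)|^2=8$. Then $K\le H^2\le4$. As in Step 1, the open disk $B$ of radius $4/3$ in $T_p\Sigma$ is a stable polar disk. We now take $q=|A|^2/2$, so that $K+q=2H^2$ and the stability form is
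\[
Q(u)=\int_B\big(|\nabla u|^2-2qu^2\big).
\]

The computation of Step 2, with $m=0$ and on smaller disks, shows that $B$ has finite area. Hence $\int_B|\nabla\varphi|^2<+\infty$. Applying stability to $\varphi_j=(\varphi-1/j)^+$ and letting $j\to\infty$, we see that $\int_Bq\varphi^2<+\infty$. Applying it to $\varphi_j+\chi$, we then get
\begin{equation}\label{Q}
Q(\varphi+\chi)\ge0\qquad\text{for all }\chi\in C_0^\infty(B).
\end{equation}
In particular, $I=-Q(\varphi)/2\pi\le0$. By Tonelli's theorem, $\int\sigma\varphi|\varphi'|$ is finite. Near $r=4/3$ the function $\int_r^{4/3}\varphi'^2$ is bounded by a multiple of $\varphi|\varphi'|$. So all the integrals leading to (\ref{I}) converge, and that identity remains valid.

For any $m>0$, Lemma \ref{L.simons} holds with $X=0$, and Proposition \ref{P.growth} applies to $q+m$. We use Proposition \ref{P.ode}(2) with $b=1$ and let $m\to0$. This gives $\int(\min\{\sigma,1\}-\sigma_0)W\ge0$. By Proposition \ref{P.ode}(1), it follows that $\int(\sigma-\sigma_0)W\ge0$. Thus both terms of (\ref{I}) are nonnegative, and so they both vanish.

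From $D\equiv0$ we get $K=-q$, that is, $H=0$. From $Q(\varphi)=0$ and (\ref{Q}) we get $\Delta\varphi+2q\varphi=0$. Since $q=-K=J_{rr}/J$, this equation reads
\[
2\varphi J_{rr}+\varphi'J_r+\varphi''J=0,\qquad J(0,\theta)=0,\quad J_r(0,\theta)=1 .
\]
As $\varphi>0$ on $[0,4/3)$, this initial value problem has a unique solution, which is $\ell_0$ by (\ref{modeleq}). Hence $B$ is isometric to $\En$. By the Codazzi equation, the Hopf differential of $B$ is holomorphic. By the Gauss equation, it has the same modulus as that of $\En$, which is a constant multiple of $dw^2$. The two differentials therefore agree after a rotation of $w$. This completes the proof of the Main Theorem. \qed

\section{Applications}

We begin with the optimality of the leading constant.

\begin{prop}\label{P.sharp}
Let $(M,g)$ be any smooth Riemannian 3-manifold and let $o\in M$. There exist stable minimal disks $\Sigma_j$ shrinking to $o$, and points $p_j\in\Sigma_j$, such that $d(p_j,\partial\Sigma_j)\to0$ and $|A(p_j)|\,d(p_j,\partial\Sigma_j)\to8\sqrt2/3$. Consequently, $8\sqrt2/3$ cannot be replaced by a smaller number in (\ref{main}), whatever constant replaces $425$.
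\end{prop}

\begin{proof}
Fix $\tau\in(0,1)$. The part $\{|w|\le\tau\}$ of $\En$ carries a Jacobi function which is positive up to the boundary. So its first Dirichlet eigenvalue for the stability operator is positive. In normal coordinates at $o$ dilated by the factor $1/\delta$, the metrics $\delta^{-2}g$ converge smoothly on compact sets to the Euclidean metric as $\delta\to0$.

By the implicit function theorem, for small $\delta$ there is a normal graph over $\{|w|\le\tau\}$ which is minimal for $\delta^{-2}g$, and these graphs converge to that part of $\En$ in $C^{2,\alpha}$. They are stable for small $\delta$, by continuity of the first eigenvalue. At their centers, the scale invariant quantity $|A|\,d$ tends to $2\sqrt2(\tau+\tau^3/3)$. Let $\tau\to1$ and take a diagonal sequence.
\end{proof}

In space forms, which are the setting of \cite{BH}, there is an estimate with no error term.

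\begin{thm}
Let $\Sigma$ be a stable $H$-surface with trivial normal bundle in a 3-manifold of constant curvature $c$, and assume that $H^2+c\ge0$. Then, at any interior point $p$,
\[
|A(p)|^2+2c\le\frac{128}{9\,d(p,\partial\Sigma)^2}.
\]
When $d(p,\partial\Sigma)$ is finite, equality implies $H^2+c=0$. Equality is attained for every $c\le0$.
\end{thm}

\begin{proof}
We use Lawson's correspondence \cite{La}. Let $h$ be the induced metric and put $A'=A+(\sqrt{H^2+c}-H)h$. The pair $(h,A')$ satisfies the Gauss and Codazzi equations of $\R^3$. So the universal cover of $\Sigma$ has an isometric immersion into $\R^3$ with second fundamental form $A'$ and mean curvature $\sqrt{H^2+c}$.

We have $|A'|^2=|A|^2+2c=|A|^2+\Ric(N)$. Thus the two stability operators coincide, and the new surface is stable, as in Step 1 above. The Main Theorem gives the inequality, and shows that equality forces $H^2+c=0$. For $c\le0$, the inverse correspondence applied to $\En$ produces a stable $\sqrt{-c}$-surface for which equality holds at the center.
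\end{proof}

In particular, stable surfaces with $H=1$ in $\mathbb H^3$ satisfy the sharp inequality $|\Ao(p)|\,d(p,\partial\Sigma)\le8\sqrt2/3$. The extremal disks lie on the Enneper cousins of Bryant \cite{Br}.

\medskip

Finally, let $\Pi:M^3\to M^2$ be a Killing submersion, as in \cite[Section 3]{RST}: a Riemannian submersion whose fibers are the orbits of a complete unit Killing field $\xi$. The next estimate requires no global hypothesis on $M^2$ and no bound on the height or the slope of the section.

\begin{thm}
Let $\Omega\subset M^2$ be a relatively compact domain, let $o\in\Omega$, and let $R$ be the distance from $o$ to $\partial\Omega$. Let $\Lambda$ be the supremum of $|\sec|$ on $\Pi^{-1}(\Omega)$. Then $\Lambda$ is finite, and any smooth section $s:\Omega\to M^3$ whose image has constant mean curvature satisfies
\[
|A(s(o))|\le\frac{8\sqrt2}{3R}+425\sqrt\Lambda .
\]
\end{thm}

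\begin{proof}
The flow of $\xi$ acts by isometries, transitively on each fiber, and $\overline\Omega$ is compact. So $\Lambda$ is finite. The surface $\Sigma=s(\Omega)$ is transverse to $\xi$. Hence its normal bundle is trivial and $g(N,\xi)$ is a Jacobi function without zeros, so that $\Sigma$ is stable. As $\Pi$ does not increase lengths, $d(s(o),\partial\Sigma)\ge R$. The Main Theorem now applies.
\end{proof}

\section{Appendix}

We prove here the one-variable inequalities used in Section 2. The functions $x$, $\sigma_0$, $\varphi$ and $W$ are those of (\ref{model}) and (\ref{weight}).

\begin{prop}\label{P.ode}\leavevmode
\begin{enumerate}
\item If $v$ is nonnegative and nondecreasing on $[0,4/3)$, then $\int_0^{4/3}vW\,dr\ge0$.
\item Let $1\le b\le4/3$, and let $\sigma:[0,4/3)\to[0,1]$ be continuous and nondecreasing, with $\sigma(0)=0$. Put $z(r)=\int_0^r(1-\sigma/2)$. Assume that, on the set where $r>0$ and $\sigma(r)<1$, the function $\sigma$ is of class $C^1$ and
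\begin{equation}\label{ode}
\sigma'\ge4b^2z\Big(1-\frac\sigma2\Big)^3 .
\end{equation}
Then
\[
\int_0^{4/3}(\sigma-\sigma_0)W\,dr\ge\frac15\log b .
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1. Estimates for the weight.}
Put $\gamma=-\varphi'=\sigma_0'=4x/(1+x^2)^3$. This function increases for $x\le1/\sqrt5$ and decreases afterwards. Its maximum is less than $\beta:=1.04$. Hence $\int_r^{4/3}\varphi'^2\le\beta\varphi(r)$, and
\begin{equation}\label{Wlow}
W\ge\varphi\,(4\gamma-\beta).
\end{equation}
We draw the following consequences, recalling that $dr=(1+x^2)dx$.

\begin{itemize}
\item If $x\ge1/10$, then $4\gamma>3/2$ and so $W\ge0$. This covers all $r\ge1/4$.
\item If $x\le1/10$, then $4\gamma\ge15x$. So the negative part of $W$ satisfies
\[
\int_0^{4/3}W^-dr\le1.01\int_0^{\infty}(\beta-15x)^+dx=1.01\,\frac{\beta^2}{30}<\frac1{25}.
\]
\item If $1/4\le r\le1/2$, then $1/5\le x\le1/2$. There $\varphi\ge3/5$ and $4\gamma\ge2.8$, so $W\ge1$.
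\item The set $T=\{r:1/2\le x(r)\le4/5\}$ is contained in $(1/2,1)$, and
\[
\int_TW\,dr\ge2\Big(\Big(\frac35\Big)^2-\Big(\frac9{41}\Big)^2\Big)-\beta\int_{1/2}^{4/5}(1-x^2)\,dx>0.62-0.18>\frac25 .
\]
\end{itemize}
We will also use that $r\gamma(r)\ge1/2$ when $1/2\le x\le1$. With $e=x^2$, this amounts to $5e-e^2/3-e^3\ge1$ on $[1/4,1]$. The left side is concave, and the inequality holds at both ends.

Now let $v\ge0$ be a bounded measurable function on $[0,1/2]$ such that
\begin{equation}\label{quasi}
v(r)\ge(1-4r^2)\sup_{[0,1/4]}v\qquad\text{for }1/4\le r\le1/2 .
\end{equation}
Since $\int_{1/4}^{1/2}(1-4r^2)\,dr=5/48$, the estimates above give
\begin{equation}\label{pos}
\int_0^{1/2}vW\,dr\ge\Big(\frac5{48}-\frac1{25}\Big)\sup_{[0,1/4]}v\ge0 .
\end{equation}
A nonnegative nondecreasing function satisfies (\ref{quasi}), and $W\ge0$ on $[1/2,4/3]$. This proves (1).

\medskip\noindent\emph{Step 2. Comparison with Enneper's disk.}
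We claim that, for all $r$,
\begin{equation}\label{comp}
\sigma(r)\ge\sigma_0\big(\min\{br,4/3\}\big).
\end{equation}
It suffices to consider $r>0$ with $\sigma(r)<1$. Put $y=(1-\sigma/2)^{-1}$, so that $z'=1/y$. On $(0,r]$, inequality (\ref{ode}) says that $y'\ge2b^2zz'$. Thus $y-b^2z^2$ is nondecreasing on $[0,r]$. Set $Y=y(r)<2$ and $Z=bz(r)$. For $0\le s\le r$ we have
\[
1\le y(s)-b^2z(s)^2\le Y-Z^2 .
\]
Consequently $Z^2\le Y-1$ and
\[
br=\int_0^ry\,bz'\,ds\le(Y-Z^2)Z+\frac{Z^3}3=YZ-\frac23Z^3 .
\]
The last expression increases with $Z$ as long as $Z^2\le Y/2$, and $Y-1<Y/2$. We may therefore replace $Z$ by $x_1=\sqrt{Y-1}<1$, which yields $br\le x_1+x_1^3/3$. Hence $br<4/3$ and $x(br)\le x_1$. As $\sigma(r)=2x_1^2/(1+x_1^2)$, this proves (\ref{comp}).

In particular, $u:=\sigma-\sigma_0$ is nonnegative. For $r\in T$ we have $br<4/3$, and (\ref{comp}) gives
\begin{equation}\label{gain}
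u(r)\ge\int_r^{br}\gamma(s)\,ds\ge\frac12\log b .
\end{equation}

\medskip\noindent\emph{Step 3. The function $u$ satisfies (\ref{quasi}).}
Put $u^*(r)=\max_{[0,r]}u$. By (\ref{modeleq}), $x-z=\frac12\int_0^ru$. Where $\sigma<1$, we deduce from (\ref{ode}), (\ref{modeleq}) and $x\le r$ that
\[
u'\ge4z\Big(1-\frac\sigma2\Big)^3-4x\Big(1-\frac{\sigma_0}2\Big)^3\ge-4(x-z)-6xu\ge-8r\,u^*(r).
\]
Suppose now that $r\le1/2$ lies beyond the first point where $\sigma=1$. Then $u'=-\sigma_0'\ge-4r$ and $u=1-\sigma_0\ge1/2$, so again $u'\ge-8r\,u^*(r)$.

Given $r\le1/2$, we integrate this inequality from a point of $[0,r]$ where $u=u^*(r)$ up to $r$. We obtain $u(r)\ge(1-4r^2)u^*(r)$, which implies (\ref{quasi}).

Finally, by (\ref{pos}), (\ref{gain}) and the nonnegativity of $uW$ on $[1/2,4/3)$,
\[
\int_0^{4/3}uW\,dr\ge\int_TuW\,dr\ge\frac25\cdot\frac12\log b .
\]
This proves (2).
\end{proof}

\end{document}
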